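# Bose–Einstein condensation and the superfluid–Mott transition in the Bose–Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bose–Einstein condensation in the thermodynamic limit for the nearest-neighbour Bose–Hubbard model, at fixed density and fixed interaction. In every dimension $d\ge2$ and at every integer filling $r$, the ground state condenses when $U\le c_dr$ and is a Mott insulator when $U\ge C_dr$. This establishes the superfluid–Mott transition and locates it up to a constant factor. For $d\ge3$ we give an explicit lower bound on the condensate fraction, which tends to one as $U\to0$, and we prove condensation at low positive temperature. The condensation proofs use neither reflection positivity nor a perturbation expansion.

## 1. Introduction

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$, let $V=L^d$, and let $U>0$. The Bose–Hubbard Hamiltonian with unit hopping is

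$$H=\sum_{\langle xy\rangle}(a_x-a_y)^*(a_x-a_y)+\frac U2\sum_x n_x(n_x-1).$$

On $N$ particles it is the restriction to symmetric functions of

$$H_N=\sum_{i=1}^N(-\Delta_i)+U\sum_{i<j}\delta_{x_i,x_j}\qquad\text{on }\ell^2(\Lambda^N).$$

By Perron–Frobenius, $H_N$ has a unique normalized positive ground state $\psi$, and $\psi$ is symmetric and translation invariant. Its energy $E_N$ therefore bounds $H_N$ from below on all of $\ell^2(\Lambda^N)$. Put

$$\mu_N=E_{N+1}-E_N,\qquad \Gamma_N=E_{N+1}+E_{N-1}-2E_N,$$

$$b=V^{-1/2}\sum_xa_x,\qquad N_0=\langle\psi,b^*b\psi\rangle .$$

Thus $\Gamma_N$ is the charge gap and $N_0$ is the number of condensed particles. We say that the ground state *condenses at density* $\rho$ if $\liminf N_0/N>0$ whenever $L\to\infty$ and $N/V\to\rho$.

### Previous results

Fisher, Weichman, Grinstein and Fisher [10] predicted that at integer filling the model passes from a condensed (superfluid) phase to a Mott insulator as $U$ grows. The insulator is accessible to perturbation theory [9, 19]. The condensed phase has been the obstacle.

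- Reflection positivity gives condensation for *hard-core* bosons at *half filling* [7, 14]. In that setting, Aizenman, Lieb, Seiringer, Solovej and Yngvason [2] obtained a transition by adding a staggered potential.
- Bru and Dorlas [6] solved the model on the complete graph. Farhat, Périce and Petrat [8] derived the mean-field energy in the limit of infinite coordination number.
- Mokrzański and Napiórkowski [16] restricted the variational problem to Gaussian states. They proved that this approximation condenses at low temperature for positive chemical potential, but has no quantum phase transition. They state the transition for $H$ itself as an open problem.
- For dilute continuum gases, energy methods give condensation in boxes whose size is tied to the diluteness; see [13].

A preprint of Sütő [17] announces condensation for continuum and hard-core lattice gases by a different route. We do not use it. We know of no previous proof of condensation for $H$ in the thermodynamic limit for any $0<U<\infty$.

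### New results

**Theorem A (the transition).** *For each $d\ge2$ there are constants $0<c_d<C_d<\infty$ such that the following holds for every integer $r\ge1$, with $N=rV$ and $L\to\infty$.*

1. *If $0<U\le c_dr$, then $\liminf N_0/N>0$ and $\Gamma_N=O(1/V)$.*
2. *If $U\ge C_dr$, then $N_0=O(1)$ and $\liminf\Gamma_N>0$.*

Part 2 is a short application of a theorem of Yarotsky. Part 1 is new, and follows from Theorems B and C. Define

$$g_\Lambda=\frac1V\sum_{p\ne0}\frac1{\sum_{i}(2-2\cos p_i)},$$

where $p$ runs over the dual torus. For $d\ge3$, $g_\Lambda$ converges as $L\to\infty$ to $g_d=(-\Delta_{\mathbb Z^d})^{-1}(0,0)$. In particular $g_3=0.2527\ldots$

**Theorem B (explicit condensate fraction).** *For all $d$, $L\ge3$, $N\ge1$ and $U>0$,*

$$\sqrt{\frac{N_0}N}\ \ge\ 1-\sqrt\sigma-\frac3{\sqrt N},\qquad \sigma=\frac{Ug_\Lambda}{1+\sqrt{\mu_N/(2d)}} .\tag{1}$$

*Consequently, for $d\ge3$ the ground state condenses at density $\rho>0$ whenever*

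$$U<\frac1{g_d}+\frac{(\rho-1)_+}{2d\,g_d^2}.\tag{2}$$

*If $Ug_d<1$, then $\liminf N_0/N\ge(1-\sqrt{Ug_d})^2$ at every density.*

For $d=3$, condition (2) holds when $U\le3.95+2.6\,(\rho-1)_+$.

**Theorem C (two dimensions).** *Let $d=2$. For every $\rho>0$, the ground state condenses at density $\rho$ for all sufficiently small $U$. There is an absolute constant $c>0$ such that it condenses whenever $\rho\ge1$ and $U\le c\rho$.*

**Theorem D (positive temperature).** *Let $d\ge3$ and $\mu>2d\,(Ug_d-1)_+^2$. There are $\beta_0<\infty$ and $c>0$ such that, for all $\beta\ge\beta_0$, the Gibbs state of $H-\mu\hat N$, with $\hat N=\sum_x n_x$, satisfies*

$$\liminf_{L\to\infty}\frac1{V^2}\sum_{x,y}\langle a_x^*a_y\rangle_{\beta,\mu}\ \ge\ c .$$

For $U\le1/g_d$, Theorem D covers every $\mu>0$. In that range it confirms for the true model the low-temperature condensation found in [16]. For the contrasting decay of correlations at high temperature, see [18].

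We do not prove that there is a single critical value of $U$. Nor do we treat non-integer densities at arbitrarily large $U$.

### Method and credits

We add to the system one particle that ignores the others, called the *ghost*. Condensation follows if the ghost cannot be identified from the resulting configuration. A second-moment estimate for this involves two replicas of the ghost. In that estimate the other particles drop out by the variational principle, leaving two particles with an attractive contact interaction.

This resembles the second-moment method for directed polymers [4]. Section 4 uses a variant of the unpredictable paths of [3, 12]. Such paths were used to prove long-range order in disordered classical models in [1, 11]. Section 2 uses standard Lee–Yang and stable-polynomial arguments [5, 15].

## 2. Convexity in the particle number

**Lemma 1.** *$\Gamma_N\ge0$ for all $N\ge1$.*

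*Proof.* Map $f\in\ell^2(\Lambda^N)$ to the polynomial $\sum_Xf(X)z_{x_1}\cdots z_{x_N}$. Then $H$ acts on polynomials with $a_x^*=z_x$, $a_x=\partial_x$ and $n_x=z_x\partial_x$. Work with polynomials of degree at most $M$, where $M>N$. Call a polynomial *stable* if it does not vanish when all variables lie in the open upper half-plane. By Hurwitz's theorem, nonzero limits of stable polynomials are stable.

We claim that $e^{-tH}$ preserves stability. The kinetic semigroup sends $P(z)$ to $P(e^{t\Delta}z)$. This preserves stability because $e^{t\Delta}$ is a stochastic matrix. The dilations $e^{sn_x}$ also preserve it.

Next we show that $\alpha\pm n_x$ preserves stability for $\alpha>M$. Fix the other variables in the upper half-plane and write $P=c\prod_{j=1}^m(z-\zeta_j)$, where $z=z_x$ and $\operatorname{Im}\zeta_j\le0$. Then

$$\frac{(\alpha+n_x)P}{zP}=\frac\alpha z+\sum_j\frac1{z-\zeta_j},\qquad \frac{z(\alpha-n_x)P}{P}=(\alpha-m)z+\sum_{j:\zeta_j\neq0}\Big(\frac1z-\frac1{\zeta_j}\Big)^{-1}.$$

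For $\operatorname{Im}z>0$, the first expression has negative imaginary part and the second has positive imaginary part. So neither vanishes. Hence $e^{-sn_x^2}=\lim_k(1-sn_x^2/k)^k$ preserves stability for $s>0$. The Trotter formula proves the claim.

Apply $e^{-tH}$ to $(1+\sum_xz_x)^M$ and set all variables equal to $z$. The result is

$$\sum_{j=0}^M\binom MjZ_j(t)z^j,\qquad Z_j(t)=\langle1,e^{-tH_j}1\rangle .$$

This polynomial is real and stable, so all its roots are real. Newton's inequalities give $Z_N^2\ge Z_{N-1}Z_{N+1}$. Since $-t^{-1}\log Z_j(t)\to E_j$ as $t\to\infty$, the lemma follows. ∎

By Lemma 1, the operator

$$K=H-\mu_N\hat N-(E_N-\mu_NN)\tag{3}$$

is nonnegative on the whole Fock space, and $K\psi=0$.

**Lemma 2.** *Let $\rho=N/V$.*

1. *$\mu_N\ge U(\rho-1)_+$.*
2. *$\langle b^*\psi,Kb^*\psi\rangle+\Gamma_NN_0\le2U\rho$.*
3. *For each $\rho_*>0$ there is $c(d,\rho_*)>0$ such that $\mu_N\ge c(d,\rho_*)\min(U,1)$ whenever $\rho\ge\rho_*$ and $L$ is large.*

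*Proof.* (1) Convexity and $E_0=E_1=0$ give $\mu_N\ge0$. Let $H_{\rm kin}$ and $H_{\rm int}$ be the two terms of $H$. Then

$$-N\mu_{N-1}\le\sum_x\langle a_x\psi,(H-E_N)a_x\psi\rangle=-\langle\psi,(H_{\rm kin}+2H_{\rm int})\psi\rangle\le-UN(\rho-1).$$

Now use $\mu_N\ge\mu_{N-1}$.

(2) We have $[b,[K,b^*]]=2U\hat N/V-\mu_N$. Its expectation in $\psi$ equals $\langle b^*\psi,Kb^*\psi\rangle+\langle b\psi,Kb\psi\rangle$. Finally, $K\ge\Gamma_N$ on the sector with $N-1$ particles.

(3) Take a cube $B$ with $|B|\rho_*\ge2$, and let $H_B$ consist of the terms of $H$ inside $B$. Then $H\ge|B|^{-1}\sum_zH_{B+z}$. Let $e(U)$ be the lowest two-particle energy of $H_B$. It is concave, vanishes at $0$, and is positive for $U>0$. So $e(U)\ge e(1)\min(U,1)$.

On $j$ particles in $B$, grouping the particles into pairs gives $H_B\ge e(U)(j-1)/2$. Therefore

$$E_N\ge\tfrac12e(U)\,(N-V/|B|)\ge e(U)N/4 .$$

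By convexity, $\mu_N\ge E_N/N$. ∎

## 3. Proof of Theorem B

Write $\mu=\mu_N$ and $\rho=N/V$. In this section $H$ means $H_{N+1}$. For $X\in\Lambda^{N+1}$, let $X_{\hat\imath}$ be $X$ with its $i$th coordinate deleted. Define

$$F_i(X)=\frac{\psi(X_{\hat\imath})}{\sqrt{(N+1)V}},\qquad R=\Big(\sum_iF_i^2\Big)^{1/2},\qquad\theta_i=\frac{F_i}R,\qquad\Phi_{ij}=R\,\theta_i\theta_j .$$

One may read $\theta_i(X)^2$ as the conditional probability that particle $i$ is the ghost. We have

$$\sum_i\theta_i^2=1,\qquad\|R\|^2=\sum_i\|F_i\|^2=\sum_{i,j}\|\Phi_{ij}\|^2=1,\qquad\sum_iF_i=b^*\psi .$$

Bose symmetry enters through the fact that

$$\theta_i(X)=\theta_j(X)\quad\text{whenever }x_i=x_j.\tag{4}$$

Let $m_i=\sum_{j\ne i}\delta_{x_i,x_j}$, and set

$$q=\sum_i\|\Phi_{ii}\|^2,\qquad \mathcal T=\sum_{i\ne j}\langle\Phi_{ij},-\Delta_i\Phi_{ij}\rangle,$$

$$D=\sum_{i\ne j}\langle\Phi_{ij},\delta_{x_i,x_j}\Phi_{ij}\rangle=\sum_i\langle\Phi_{ii},m_i\Phi_{ii}\rangle .$$

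The two expressions for $D$ agree by (4).

**Lemma 3 (two-replica inequality).** *For every $\kappa\ge1$,*

$$(1-q)\Gamma_N+q\big[\mu-2d(\kappa-1)^2\big]+2\kappa\mathcal T\le2UD.$$

*Proof.* Put $W_i=(\kappa-1)(-\Delta_i)-Um_i$. Since $F_i$ does not depend on $x_i$, we have $(H+W_i)F_i=E_NF_i$. Consider

$$\mathcal E=\langle R,HR\rangle+\sum_{i,j}\langle\Phi_{ij},(H+W_i+W_j)\Phi_{ij}\rangle-2\sum_i\langle F_i,(H+W_i)F_i\rangle .$$

*Upper bound on $\mathcal E$.* Expand in matrix elements in the position basis. The diagonal elements cancel because $\sum_i\theta_i^2=1$. Suppose $X'$ is obtained from $X$ by a hop of particle $k$, and put

$$s=\sum_i\theta_i(X)\theta_i(X'),\qquad t=(\kappa-1)\theta_k(X)\theta_k(X').$$

The ordered pair $(X,X')$ contributes

$$R(X)R(X')\big[-1-s^2-2st+2(s+t)\big]=R(X)R(X')\big[t^2-(1-s-t)^2\big].$$

This is at most $(\kappa-1)^2\Phi_{kk}(X)\Phi_{kk}(X')$. The adjacency operator of $\Lambda$ has norm $2d$, so

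$$\mathcal E\le2d(\kappa-1)^2q .$$

*Lower bound on $\mathcal E$.* For $i\ne j$,

$$H+W_i+W_j=H_{N-1}+\kappa(-\Delta_i-\Delta_j)-U\delta_{x_i,x_j},$$

where $H_{N-1}$ acts on the other $N-1$ coordinates. For $i=j$,

$$H+2W_i=H_N+(2\kappa-1)(-\Delta_i)-Um_i\ \ge\ E_N-Um_i .$$

Also $\langle R,HR\rangle\ge E_{N+1}$. Therefore

$$\mathcal E\ge E_{N+1}+(1-q)E_{N-1}+qE_N-2E_N+2\kappa\mathcal T-2UD .$$

The first four terms sum to $(1-q)\Gamma_N+q\mu$. Comparing the two bounds proves the lemma. ∎

Take $\kappa=1+\sqrt{\mu/(2d)}$. Lemmas 1 and 3 give $\kappa\mathcal T\le UD$.

By Fourier expansion and Cauchy–Schwarz, every $f\in\ell^2(\Lambda)$ satisfies

$$|f(z)|\le V^{-1/2}\|f\|+\sqrt{g_\Lambda\langle f,-\Delta f\rangle}.$$

Apply this to $\Phi_{ij}$ as a function of $x_i$, at the point $z=x_j$. Then take the $\ell^2$ norm over the other coordinates and over $i\neq j$. This gives

$$\sqrt D\le V^{-1/2}+\sqrt{g_\Lambda\mathcal T}\le V^{-1/2}+\sqrt{\sigma D}.$$

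Hence

$$D^{-1/2}\ge(1-\sqrt\sigma)\sqrt V.\tag{5}$$

It remains to relate $D$ to $N_0$. Let $A_k=\sum_{X,i}R^2m_i\theta_i^k$. Then $A_4=D$, and summing over $x_i$ first shows that $A_2=\rho$. Hölder's inequality gives

$$A_1\ge A_2^{3/2}A_4^{-1/2}=\rho^{3/2}D^{-1/2}.\tag{6}$$

The off-diagonal entries of $H$ are nonpositive, and $\sum_iF_i(X)F_i(X')\le R(X)R(X')$. Thus

$$\langle R,HR\rangle\le\sum_i\langle F_i,HF_i\rangle=E_N+U\rho .$$

With $K$ as in (3), this says $0\le\langle R,KR\rangle\le U\rho-\mu$. In particular $0\le\mu\le U\rho$.

Since $Kb^*\psi=\sum_i(Um_i-\mu)F_i$, we have

$$UA_1=\mu\langle R,b^*\psi\rangle+\langle R,Kb^*\psi\rangle\le U\rho\sqrt{N_0+1}+\sqrt2\,U\rho .$$

The last step uses Cauchy–Schwarz for the nonnegative form $K$, and Lemma 2(2). Combining this with (5) and (6) gives

$$\sqrt{N_0+1}+\sqrt2\ge(1-\sqrt\sigma)\sqrt N ,$$

which implies (1).

Finally, let $a=(\rho-1)_+/(2dg_d^2)$, where $\rho$ is now the limiting density. Condition (2) gives $U-1/g_d<\min(U,a)\le\sqrt{Ua}$. By Lemma 2(1), this implies $\limsup\sigma<1$. The last assertion of Theorem B follows from $\sigma\le Ug_\Lambda$. ∎

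## 4. A ghost that follows a random route

To reach $d=2$ and positive temperature, we confine the ghost to a box and move the box along a random route.

Let $Q=\{1,\dots,\ell-1\}^d$, with adjacency operator $\mathsf A_Q$. The eigenfunctions and eigenvalues of $2d-\mathsf A_Q$ are

$$\phi^{(j)}(x)=\prod_{i=1}^d\sqrt{2/\ell}\,\sin\frac{\pi j_ix_i}{\ell},\qquad\lambda_j=\sum_i\Big(2-2\cos\frac{\pi j_i}\ell\Big),\qquad j\in Q.$$

Write $\phi$ and $\lambda$ for those with $j=\mathbf 1=(1,\dots,1)$. We use the elementary bounds

$$\lambda\le d\pi^2\ell^{-2},\qquad\lambda_j-\lambda\ge4(|j|^2-d)\ell^{-2},\qquad|\phi^{(j)}|\le j_1\cdots j_d\,\phi .\tag{7}$$

Define

$$G_\ell=\max_{z\in Q}\sum_{j\ne\mathbf 1}\frac{\phi^{(j)}(z)^2}{\lambda_j-\lambda}.$$

Then

$$G_\ell\le C\log\ell\quad(d=2),\qquad\limsup_{\ell\to\infty}G_\ell\le g_d\quad(d\ge3).\tag{8}$$

The first bound follows from (7). For the second, write

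$$\frac1{\lambda_j-\lambda}=\frac1{\lambda_j}+\frac\lambda{\lambda_j(\lambda_j-\lambda)}.$$

The first term contributes at most the Dirichlet Green function at $(z,z)$, which is at most $g_d$. The second contributes at most $C\ell^{2-d}\sum_{j\in Q}|j|^{-4}=o(1)$.

**Proposition 4.** *For each $d\ge2$ there are $\ell_*\ge3$ and $C_*<\infty$ with the following property. Suppose $\ell\ge\ell_*$, $\kappa\ge1$, and*

$$\mu\ge2d(\kappa-1)^2+d\pi^2\ell^{-2},\qquad U\big(G_\ell+C_*\ell^{2-d}\big)\le\kappa.\tag{9}$$

*(a) If $\mu=\mu_N$ and $L\ge L_0(d,\ell)$, then $N_0+1\ge V/(15\ell^d)$.*

*(b) If $d\ge3$ and $\beta\ge\beta_0(d,\ell)$, then $\langle b^*b\rangle_{\beta,\mu}\ge V/(15\ell^d)$ for all large $L$.*

We prove both parts together. Below, $C$ denotes constants that depend only on $d$. A small number $\delta=\delta(d)>0$ is fixed at the end of the proof, and the constants $C$ do not depend on it.

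### 4.1 Parameters and single steps

Put $\varepsilon=\delta^2$, $\ell_*=\lceil3/\delta\rceil$ and $h=\kappa(2d-\lambda-\mathsf A_Q)$. By (7) and the eigenfunction expansion, there is $t_0=t_0(d,\varepsilon)$ such that

$$e^{-\tau h}(x,x')\ge e^{-\varepsilon}\phi(x)\phi(x')\qquad\text{whenever }\kappa\tau\ge t_0\ell^2.\tag{10}$$

Set $C_*=2^{d+2}t_0/\varepsilon$.

The ghost makes $n+1=mp$ steps, each of duration $\tau$, where $L/8\le n\le L/4$. The physical system is observed for a time $\Theta=p\tau$. The parameters are chosen as follows.

- In case (a), take $m=1$ and $\tau=t_0\ell^2/\kappa$.
- In case (b), take $p=\lfloor\beta\kappa/(t_0\ell^2)\rfloor$ and $\tau=\beta/p$, so that $\Theta=\beta$. Choose $\beta_0$ so large that $p\ge\ell$ and $e^{\varepsilon p}\ge2\ell^{2d}$. A suitable $m$ exists for large $L$.

In both cases $t_0\ell^2\le\kappa\tau\le2t_0\ell^2$.

For any space of jump paths, our reference measure sums over the initial state and the sequence of jumps, and integrates over the ordered jump times. For a nearest-neighbour path $\gamma:[0,\tau]\to Q$, define the densities

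$$\nu^0(\gamma)=\kappa^{\#\text{jumps}}e^{-\tau\kappa(2d-\lambda)},\qquad\nu(\gamma)=\frac{\phi(\gamma(0))\,\phi(\gamma(\tau))}{e^{-\tau h}(\gamma(0),\gamma(\tau))}\,\nu^0(\gamma).$$

With endpoints $x,x'$ fixed, $\nu^0$ integrates to $e^{-\tau h}(x,x')$ and $\nu$ integrates to $\phi(x)\phi(x')$. By (10), $\nu\le e^\varepsilon\nu^0$.

### 4.2 Routes

Fix $y\in\{0,\dots,L-1\}^d$ with $L/4\le y_1\le L/2$. Consider the tent functions

$$\chi_{j,i}(k)=(1-|2^{-j}k-i|)_+,\qquad j\ge0,\ i\in\mathbb Z,$$

whose supports lie in $[0,n]$. Let the vectors $\zeta_{j,i}$ be independent and uniform on $\{0\}^{d-2}\times[0,1]^2$. For $0\le k\le n$, set

$$f(k)=\sum_{j,i}2^{3j/4}\chi_{j,i}(k)\,\zeta_{j,i},\qquad c_k=\big\lfloor ky/n+\delta\ell f(k)\big\rfloor ,$$

rounding coordinatewise. We call $c=(c_k)$ the *route*.

Let $Q_k,\phi_k,h_k,\nu_k$ be the translates of $Q,\phi,h,\nu$ by $c_k$ on the torus. We have $c_0=0$ and $c_n=y$. Since $\sum_j2^{-j/4}<\infty$ and $\delta\ell\ge1$, we also have $|c_{k+1}-c_k|_1\le C\delta\ell$. A unit shift changes $\phi$ by at most $\sqrt\lambda$ in norm. Hence, for small $\delta$,

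$$\langle\phi_k,\phi_{k+1}\rangle=1-\tfrac12\|\phi_k-\phi_{k+1}\|^2\ge e^{-C\varepsilon}.\tag{11}$$

Primes will refer to a second, independent route. Define the set of *collisions*

$$S=\{k:Q_k\cap Q_k'\ne\emptyset\}.$$

It always contains $0$ and $n$.

**Lemma 5.** *For large $L$ and every $r\geq0$,*

$$\mathbb E\binom{|S|-2}r\le(C\delta^{-4/3})^r .$$

*Proof.* Fix $0=k_0<k_1<\dots<k_r<n$, and let $s=\min(k_r-k_{r-1},\,n-k_r)$. There is a tent supported in $[k_{r-1},n]$ with $2^j\ge s/4$ and $\chi_{j,i}(k_r)\ge\frac12$. If $s=1$, take $j=0$ and $i=k_r$. Otherwise take $s/4<2^j\le s/2$, and let $i$ be an integer nearest to $2^{-j}k_r$.

Condition on the second route and on all coefficients except that of this tent. This determines whether $k_1,\dots,k_{r-1}$ are collisions. The last two coordinates of $\delta\ell f(k_r)$ remain independent and uniform on intervals. For large $L$, these intervals have length between $\frac12\delta\ell(s/4)^{3/4}$ and $L$.

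A collision at $k_r$ requires each of these two coordinates to lie within $\ell$ of a given value modulo $L$. Its conditional probability is therefore at most $\min(1,C\delta^{-2}s^{-3/2})$. Each value of $s$ arises from at most two values of $k_r$, so the sum of this bound over $k_r$ is at most $C\delta^{-4/3}$. Induction on $r$ finishes the proof. ∎

For $0\le i<p$, call the set of steps $k\equiv i\pmod p$ *layer* $i$. We will use the following fact:

$$\text{within a layer, the sets }Q_k\cup Q_k'\text{ are pairwise disjoint.}\tag{12}$$

In case (a), each layer has only one step. In case (b) we have $d\ge3$, so both routes have first coordinate $\lfloor ky_1/n\rfloor$. For different steps in one layer, these coordinates differ by at least $p\ge\ell$ and at most $L/2$.

### 4.3 A second-moment bound on the correlation function

In case (a), let $K$ be as in (3) and put $\mathsf B=|\psi\rangle\langle\psi|$. In case (b), put $K=H-\mu\hat N$ and $\mathsf B=Z^{-1}\,\mathrm{Id}$, where $Z=\operatorname{Tr}e^{-\beta K}$. In both cases $K=H-\mu\hat N-E$ for a constant $E$. The kernel of $\mathsf B$ in the occupation basis is nonnegative, and $\operatorname{Tr}\mathsf Be^{-\Theta K}=1$.

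A *trajectory* is a path $\omega:[0,\Theta]\to\mathbb N_0^\Lambda$ in which each jump moves one particle to a neighbouring site. Put

$$v(r)=(2d-\mu)r+\tfrac U2r(r-1).$$

The Dyson series writes the kernel of $e^{-\Theta K}$ as the integral over trajectories of

$$w(\omega)=e^{\Theta E}\prod_xw_x(\omega),\qquad w_x(\omega)=e^{-\int_0^\Theta v(\omega_t(x))\,dt}\prod\sqrt r .\tag{13}$$

The last product has one factor $\sqrt r$ for each change of $\omega_t(x)$ between $r-1$ and $r$.

Write $a(\phi)=\sum_x\phi(x)a_x$, and let $e_x$ be the occupation vector of one particle at $x$. The correlation function

$$\mathcal C(y)=\operatorname{Tr}\big[\mathsf B\,a(\phi(\cdot-y))\,e^{-\Theta K}a(\phi)^*\big]$$

is the integral, over trajectories $\omega$ and sites $u_0,u_1$, of

$$W(\omega,u_0,u_1)=\phi_0(u_0)\phi_n(u_1)\sqrt{\omega_0(u_0)\,\omega_\Theta(u_1)}\;B\,w(\omega).$$

Here $B$ abbreviates $\mathsf B(\omega_0-e_{u_0},\,\omega_\Theta-e_{u_1})$.

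Given a route $c$, sample a ghost path $\gamma:[0,m\Theta]\to\Lambda$. It consists of steps $\gamma^0,\dots,\gamma^n$ with matching endpoints, and has probability density

$$P_c(\gamma)=z_c^{-1}\phi_0(u_0)\phi_n(u_1)\prod_{k=0}^n\nu_k(\gamma^k),\qquad z_c=\prod_{k=0}^{n-1}\langle\phi_k,\phi_{k+1}\rangle ,$$

where $u_0=\gamma(0)$ and $u_1=\gamma(m\Theta)$. Wrap the path around the time interval by setting

$$\hat\gamma_t=\sum_{j=0}^{m-1}e_{\gamma(j\Theta+t)}.$$

The steps of layer $i$ then occupy the time interval $[i\tau,(i+1)\tau]$.

Independently, sample a trajectory $\xi$ with probability density $\mathsf B(\xi_0,\xi_\Theta)w(\xi)$, and put $\omega=\xi+\hat\gamma$. The vectors $\hat\gamma_0-e_{u_0}$ and $\hat\gamma_\Theta-e_{u_1}$ are equal, and they vanish in case (a). So $\mathsf B(\xi_0,\xi_\Theta)=B$ in both cases. The triple $(\omega,u_0,u_1)$ therefore has density

$$q_c=B\sum_{\gamma\prec\omega}P_c(\gamma)\,w(\omega-\hat\gamma).$$

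Here $\gamma\prec\omega$ means that $\gamma$ runs from $u_0$ to $u_1$, its jumps are distinct jumps of $\omega$, and $\omega-\hat\gamma\ge0$.

We have $\int\mathbb E q_c=1$, and $W>0$ wherever $q_c>0$. Cauchy–Schwarz gives

$$1\le\mathcal C(y)\;\mathbb E\,M(c,c'),\qquad M(c,c')=\int\frac{q_cq_{c'}}W .\tag{14}$$

Explicitly,

$$M=\frac1{z_cz_{c'}}\int\sum_{\gamma,\gamma'\prec\omega}\frac{\phi_0(u_0)\phi_n(u_1)\,B}{\sqrt{\omega_0(u_0)\,\omega_\Theta(u_1)}}\cdot\frac{w(\omega-\hat\gamma)\,w(\omega-\hat\gamma')}{w(\omega)}\prod_k\nu_k(\gamma^k)\nu_k'(\gamma'^k).\tag{15}$$

We will prove that, for every pair of routes,

$$M(c,c')\le e^{C\varepsilon|S|}.\tag{16}$$

### 4.4 Steps without a collision integrate out

For each $k\notin S$, remove the two paths $\gamma^k$ and $\gamma'^k$ from $\omega$ during their layer. Remove them also from $\hat\gamma$ and $\hat\gamma'$ respectively.

This does not change the ratio of weights in (15). Indeed, (13) factorizes over sites and layers. During the layer of $k$, a site $x\in Q_k$ is not visited by $\hat\gamma'$, by (12) and because $k\notin S$. Its factor in the ratio is therefore $w_x(\omega-\hat\gamma)$, both before and after the removal. The same argument applies to $Q_k'$.

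The removed paths are now free integration variables, subject only to matching endpoints. Consider a maximal run $k,\dots,l$ of steps outside $S$. Integrating over it produces:

- the number $\prod_{j=k}^{l-1}\langle\phi_j,\phi_{j+1}\rangle\langle\phi'_j,\phi'_{j+1}\rangle$;
- the function $\phi_k\otimes\phi_k'$, evaluated at the final positions of step $k-1$;
- the function $\phi_l\otimes\phi_l'$, evaluated at the initial positions of step $l+1$.

The numbers cancel all but at most $4|S|$ of the factors in $z_cz_{c'}$. By (11), the uncancelled factors cost at most $e^{C\varepsilon|S|}$. For $k\in S$ we replace $\nu$ by $\nu^0$, at a total cost of at most $e^{2\varepsilon|S|}$.

We write what remains as a product of operators. Let $S_i$ be the set of collisions in layer $i$. Let $\mathcal K_i$ be the Hilbert space with orthonormal basis

$$|\eta;(x_k,x_k')_{k\in S_i}\rangle,\qquad\eta\in\mathbb N_0^\Lambda,\quad x_k\in Q_k,\quad x_k'\in Q_k',\quad\eta(x_k),\eta(x_k')\ge1.$$

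We call $x_k$ and $x_k'$ *marks*. By (12), a site carries marks from at most one pair.

By (13) and (15), the weight of layer $i$ is the Dyson series of $e^{-\tau A_i}$, where $A_i$ is the following symmetric matrix.

- **Diagonal entries.** These equal $-E+2\kappa(2d-\lambda)|S_i|$ plus a sum over sites. A site with $r$ particles contributes $v(r)$, $v(r-1)$ or $2v(r-1)-v(r)$, according as it has $0$, $1$ or $2$ marks.
- **Hops.** A hopping particle carries $t\in\{0,1,2\}$ marks, which must stay in their boxes. The entry is $-\kappa^t$ times one factor for each of the two sites involved. If the occupation of such a site changes between $r-1$ and $r$ while $s$ marks stay there, its factor is

$$\alpha_{s,t}(r)=r^{(1-s-t)/2}(r-1)^{s/2}.\tag{17}$$

To check (17), note that the denominator $w(\omega)$ contributes $r^{-1/2}$. Each of the two numerators contributes $1$ if its mark moves with the particle, $\sqrt{r-1}$ if its mark stays at the site, and $\sqrt r$ otherwise.

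It remains to describe the junctions between layers. A pair of marks is created at the start of each run of collisions. If the run follows a step $l\notin S$, the creation is performed by the isometry

$$|\eta;\dots\rangle\mapsto\sum_{x,x'}\phi_l(x)\phi'_l(x')\,|\eta+e_x+e_{x'};\dots,(x,x')\rangle .$$

At step $0$ it is performed by the contraction

$$|\eta;\dots\rangle\mapsto\sum_u\frac{\phi_0(u)}{\sqrt{\eta(u)+1}}\,|\eta+e_u;\dots,(u,u)\rangle .$$

At the end of a run, the pair is removed by the adjoint of a map of the same type, the second type being used at step $n$. Pairs that continue are relabelled and projected onto their new boxes. Every junction is therefore a contraction, which we denote by $I_i$. We have shown that

$$M\le e^{C\varepsilon|S|}\times\begin{cases}\langle\psi,\,I_p\,e^{-\tau A_{p-1}}I_{p-1}\cdots e^{-\tau A_0}I_0\,\psi\rangle&\text{in case (a)},\\[2pt] Z^{-1}\operatorname{Tr}\big[e^{-\tau A_{p-1}}I_{p-1}\cdots e^{-\tau A_0}I_0\big]&\text{in case (b)}.\end{cases}\tag{18}$$

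In case (b), $I_0:\mathcal K_{p-1}\to\mathcal K_0$ is the junction that closes the time circle.

### 4.5 The other particles decouple

For $k\in S$, define the space

$$\mathcal G_k=\ell^2(Q_k\times Q_k')\oplus\ell^2(Q_k\cap Q_k'),$$

and on it the operator

$$\mathfrak h_k=\big(h_k\otimes1+1\otimes h_k'-2U\delta_{x,x'}\big)\oplus\big(\mu-2d+2\kappa(2d-\lambda)-\kappa^2\mathsf A_{Q_k\cap Q_k'}\big).$$

Let $\mathcal F$ be the bosonic Fock space. The next lemma is the operator counterpart of Lemma 3.

**Lemma 6.** *There is an isometry $J:\mathcal K_i\to\mathcal F\otimes\bigotimes_{k\in S_i}\mathcal G_k$ such that*

$$A_i=J^*\Big(K+\sum_{k\in S_i}\mathfrak h_k\Big)J .$$

*Moreover, $\mathfrak h_k\ge-\varepsilon/\tau$.*

*Proof.* The target space describes unmarked bosons together with, for each $k$, either two singly marked particles $\bullet,\circ$ or one doubly marked particle $\odot$. We define $J$ site by site. At a site with $r$ particles:

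- with no mark, the image is $r$ unmarked bosons;
- with one mark, it is $r-1$ unmarked bosons and the corresponding singly marked particle;
- with two marks, it is

$$\sqrt{1-1/r}\;|r-2;\bullet\circ\rangle+\sqrt{1/r}\;|r-1;\odot\rangle .$$

The occupation numbers and the marks can be read off from each component of the image. So $J$ is an isometry.

The diagonal entries of the two sides clearly agree at sites with at most one mark. At a site with two marks, they agree by the identity

$$2v(r-1)-v(r)=\Big(1-\frac1r\Big)\big[v(r-2)-2U\big]+\frac1r\big[v(r-1)+\mu-2d\big].$$

Both sides of this identity equal $v(r-2)-U$.

In $K+\sum_k\mathfrak h_k$, a particle with $t$ marks hops with coefficient $-\kappa^t$. Each hop is a product of operators at two sites. Its compression by $J$ is thus the product of two one-site matrix elements. For $(s,t)=(0,0),(1,0),(0,1),(1,1),(0,2)$, these elements are respectively

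$$\sqrt r,\qquad\sqrt{r-1},\qquad1,\qquad\sqrt{1-1/r},\qquad\sqrt{1/r}.$$

For $(s,t)=(2,0)$ the element is

$$\sqrt{\frac{r-1}r}\sqrt{\frac{r-2}{r-1}}\,\sqrt{r-2}+\frac{\sqrt{r-1}}{\sqrt{r(r-1)}}=\frac{r-1}{\sqrt r}.$$

All six values agree with (17). This proves the identity for $A_i$.

We turn to the lower bound. Since $\|\mathsf A_{Q_k\cap Q_k'}\|\le2d-\lambda$, the second block of $\mathfrak h_k$ is at least

$$\mu-\lambda-(\kappa-1)^2(2d-\lambda).$$

This is nonnegative by (7) and (9).

For the first block, expanding $f\in\ell^2(Q)$ in eigenfunctions gives

$$|f(z)|\le(2/\ell)^{d/2}\|f\|+\sqrt{G_\ell\langle f,hf\rangle/\kappa}.$$

Square this using $(a+a')^2\le a^2/(1-\vartheta)+a'^2/\vartheta$, with $\vartheta=UG_\ell/\kappa$. By (9), $1-\vartheta\ge UC_*\ell^{2-d}/\kappa$. Hence

$$U|f(z)|^2\le\langle f,hf\rangle+\frac{2^d\kappa}{C_*\ell^2}\|f\|^2\le\langle f,hf\rangle+\frac\varepsilon{2\tau}\|f\|^2 .$$

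Applying this once in each of the variables $x$ and $x'$ bounds the first block below by $-\varepsilon/\tau$. ∎

### 4.6 End of the proof of Proposition 4

In case (a) we have $K\ge0$. Lemma 6 gives $\|e^{-\tau A_i}\|\le e^{\varepsilon|S_i|}$, and (16) follows from (18).

In case (b), note that $A_i$ is a direct sum of finite matrices and that $\dim\mathcal G_k\le2\ell^{2d}$. Lemma 6 and the min–max principle give

$$\operatorname{Tr}e^{-\beta A_i}\le Z\prod_{k\in S_i}\operatorname{Tr}e^{-\beta\mathfrak h_k}\le Z\big(2\ell^{2d}e^{\varepsilon p}\big)^{|S_i|}\le Ze^{2\varepsilon p|S_i|}.$$

So the Schatten $p$-norm of $e^{-\tau A_i}$ is at most $Z^{1/p}e^{2\varepsilon|S_i|}$. Hölder's inequality for the trace in (18) again gives (16).

By (16), Lemma 5 and $\varepsilon=\delta^2$,

$$\mathbb EM\le e^{2C\delta^2}\sum_{r\ge0}\big[(e^{C\delta^2}-1)\,C\delta^{-4/3}\big]^r .$$

The bracket is $O(\delta^{2/3})$. Fix $\delta=\delta(d)$ so small that the right side is at most $3$. Then (14) gives $\mathcal C(y)\ge1/3$.

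For large $L$, this holds for at least $V/5$ values of $y$. For all other $y$ we have $\mathcal C(y)\ge0$. By translation invariance,

$$\frac V{15}\le\sum_y\mathcal C(y)=\|\phi\|_1^2\operatorname{Tr}\big[\mathsf B\,b\,e^{-\Theta K}b^*\big],\qquad\|\phi\|_1^2\le\ell^d .$$

In case (a) the trace is at most $\|b^*\psi\|^2=N_0+1$. In case (b) it equals $\langle b^*b\rangle_{\beta,\mu}$. ∎

## 5. Proofs of Theorems D, C and A

**Proof of Theorem D.** By the hypothesis, we can choose $\kappa\ge1$ with $\kappa>Ug_d$ and $2d(\kappa-1)^2<\mu$. By (8), both conditions in (9) hold for large $\ell$. Apply Proposition 4(b). ∎

**Proof of Theorem C.** By (8), there is an absolute constant $C_1$ with $G_\ell+C_*\le C_1\log\ell$ for all $\ell\ge\ell_*$.

Suppose first that $N/V\ge\rho_*$ and $U\le1$. Lemma 2(3) gives $\mu_N\ge c_1U$, where $c_1=c(2,\rho_*)$. Take

$$\kappa=1,\qquad\ell=\max\Big(\ell_*,\Big\lceil\pi\sqrt{2/(c_1U)}\Big\rceil\Big).$$

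The first condition in (9) holds. Since $U\log\ell\to0$ as $U\to0$, the second holds for all $U\le U_0(\rho_*)$. Proposition 4(a), with $\rho_*=\rho/2$, gives the first assertion.

Now let $\rho\ge1$ and $U\le c\rho$. By the first part we may assume $U>U_0(1/2)$. If $c$ is small, this forces $\rho\ge3$. For large $L$, Lemma 2(1) then gives

$$\mu_N\ge U\rho/2\ge U^2/(2c).$$

Take $\ell=\ell_*$ and $\kappa=1+UC_1\log\ell_*$. The second condition in (9) holds by construction. Because $U>U_0(1/2)$, the right side of the first condition is at most an absolute constant times $U^2$. So the first condition holds when $c$ is small, and Proposition 4(a) applies. ∎

**Proof of Theorem A.** In part 1, condensation follows from Theorem B for $d\ge3$ and from Theorem C for $d=2$. Lemma 2(2) then gives $\Gamma_N\le2Ur/N_0=O(1/V)$.

For part 2 we use the following form of Yarotsky's theorem [19, Theorem 1(1)], which allows infinite-dimensional site spaces.

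> Let $\Lambda_0\subset\mathbb Z^d$ be finite. Let $h_x$ be the translates of an operator on the sites of $\Lambda_0$ that is diagonal in a product basis, annihilates the product of a distinguished one-site basis vector, and is at least $1$ on the orthogonal complement. There are $\alpha_1,\alpha_2>0$, depending only on $d$ and $\Lambda_0$, with the following property. If $\varphi_x$ are the translates of a symmetric form on the same sites with $\pm\varphi_x\le\alpha_1h_x+\alpha_2$, then $\sum_x(h_x+\varphi_x)$ on periodic cubes has a nondegenerate ground state, with a gap bounded below uniformly in the volume.

Let $\Lambda_0$ consist of $0$ and the coordinate vectors $\hat e_1,\dots,\hat e_d$. Put

$$h_x=\sum_{z\in x+\Lambda_0}(n_z-r)^2,\qquad\varphi_x=-\frac{2(d+1)}U\sum_{i=1}^d\big(a_x^*a_{x+\hat e_i}+a_{x+\hat e_i}^*a_x\big).$$

With $\mu=2d+U(r-\frac12)$, we have

$$\sum_x(h_x+\varphi_x)=\frac{2(d+1)}U(H-\mu\hat N)+\text{const}.$$

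For $z=x+\hat e_i$,

$$\pm(a_x^*a_z+a_z^*a_x)\le n_x+n_z\le h_x+2r .$$

So the theorem applies when $U\ge C_dr$. It also applies with $\varphi_x$ replaced by $s\varphi_x$, for every $s\in[0,1]$. The ground state is nondegenerate along this path, so its particle number keeps the value $rV$ that it has at $s=0$.

The uniform gap now bounds both $E_{N+1}-E_N-\mu$ and $E_{N-1}-E_N+\mu$ below by a positive constant. Their sum is $\Gamma_N$, so $\liminf\Gamma_N>0$. Finally, Lemma 2(2) gives $N_0\le2Ur/\Gamma_N=O(1)$. ∎
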